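\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}^d}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\sm}{\setminus}

\begin{document}
\title{Phase Coexistence in the Random Field Ising Model with an Arbitrary Distribution of the Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Ising model on $\Z$, $d\geq 3$, in a weak i.i.d. random field whose law need not be symmetric or have any moments. We show that at every temperature below the critical temperature of the pure model, the plus and minus phases coexist at a suitable value of the uniform field. At low temperatures the Gibbs state is unique at all other values.
\end{abstract}

\section{Introduction and Formulation of Results.}

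The purpose of this paper is to prove that the first order phase transition of the Ising model survives weak disorder that does not respect the symmetry between the two phases. The random field Ising model on $\Z$ has the formal Hamiltonian
\begin{equation}
\label{ham}
H(\sigma)=-\sum_{x\sim y}\sigma_x\sigma_y-\sum_x h_x\sigma_x,\qquad h_x=u+\eta_x,
\end{equation}
where $\sigma_x=\pm1$, $u$ is a real parameter, and the $\eta_x$ are i.i.d. real random variables. Fix an inverse temperature $\beta$. Let $\mu^{\pm}_u$ be the Gibbs states obtained from plus and minus boundary conditions, and put $m^{\pm}(u)=\E\,\mu^{\pm}_u(\sigma_0)$. By the FKG inequality and ergodicity, the Gibbs state is almost surely unique if $m^+(u)=m^-(u)$, and almost surely not unique otherwise. We write $\beta_c$ and $m^*=m^*(\beta)$ for the critical point and the spontaneous magnetization of the pure model.

Imry and Ma \cite{IM} predicted that a weak random field destroys the transition for $d\leq2$ and preserves it for $d\geq3$. The first statement was proved by Aizenman and Wehr \cite{AW}. Chalker \cite{Ch} and Fisher, Fr\"ohlich and Spencer \cite{FFS} obtained the second in an approximation that ignores contours within contours. It was then proved by Imbrie \cite{Im} for the ground state and by Bricmont and Kupiainen \cite{BK} at low temperatures. Ding and Zhuang \cite{DZ} found a short proof by a Peierls argument, and Ding, Liu and Xia \cite{DLX} reached all $\beta>\beta_c$.

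These results on $d\ge3$ concern symmetric fields with light tails, for which the transition takes place at $u=0$. The symmetry is essential to the proofs. In \cite{BK} it keeps the renormalized fields centered. In \cite{DZ} and \cite{DLX} it allows one to reverse the field inside a contour without changing its law, and the general version of that argument in \cite{CZLZ} also assumes a local symmetry. On the other hand, there is no such symmetry when (\ref{ham}) describes a fluid in a porous medium (see e.g. \cite{MSC}). In that case the location of the transition is not known in advance. Zahradn\'{\i}k \cite{Za} proposed a Pirogov--Sinai extension of the method of \cite{BK} at low temperatures, but we know of no complete proof of coexistence for general asymmetric fields.

Our only assumption on the disorder is that it is small in probability:
\begin{equation}
\label{weak}
\Pr(|\eta_0|>\eps)\leq\eps .
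\end{equation}
Every real random variable satisfies (\ref{weak}) after multiplication by a small constant. We prove two theorems.

\begin{theorem}
Let $d\geq3$. There are $\eps>0$ and $\beta_0<\infty$, depending only on $d$, with the following property. For every $\beta\geq\beta_0$ and every law satisfying (\ref{weak}) there is a number $u_*$ such that
\[
m^+(u_*)\geq \tfrac{9}{10},\qquad m^-(u_*)\leq-\tfrac{9}{10},
\]
and for each $u\neq u_*$ the Gibbs state is almost surely unique.
\end{theorem}

{\bf Remark 1.} Since $\eps$ does not depend on $\beta$, and the proof gives $|u_*|\leq 2d+2$, one can let $\beta\to\infty$ along a subsequence. This yields a value of $u$ at which the maximal and the minimal ground states differ.

If $\eps$ is allowed to depend on $\beta$, coexistence holds throughout the ordered phase of the pure model.

\begin{theorem}
Let $d\geq3$, $\beta>\beta_c$ and $\delta>0$. If $\eps$ is small enough in terms of $d,\beta,\delta$, then for every law satisfying (\ref{weak}) there is a number $u_*$ with $|u_*|\leq C(d,\beta)\,\eps$ such that
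\[
m^+(u_*)\geq m^*-\delta,\qquad m^-(u_*)\leq-m^*+\delta .
\]
\end{theorem}

{\bf Remark 2.} One has $m^+(u)\leq m^-(u')$ for $u<u'$, see (\ref{order}). Thus for $\delta<m^*$ the magnetization changes sign only at $u_*$, and does so by a jump. We do not claim uniqueness of the Gibbs state away from $u_*$ when $\beta<\beta_0$.

{\bf Remark 3.} Suppose that $\Pr(|\eta_0|>r)$ decays like $r^{-\alpha}$ with $\alpha<d/(d-1)$. Then the largest field in a big cube exceeds the surface area of the cube, and a literal Imry--Ma argument would predict no transition. This prediction fails because a very large field only freezes its own spin, and such sites are sparse.

{\bf Remark 4.} We choose $u$ in a finite cube so that the mean free energies with plus and minus boundary conditions agree. Assuming that both phases are roughly stable, we bound the free energy inside a contour by a conditional expectation of the free energy of the whole cube. Such conditional expectations, familiar from \cite{AW}, have martingale increments for any law of the field. The resulting Peierls estimate improves the assumed stability, and we conclude by continuity in the strength of the disorder.

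Section 2 contains the proof of Theorem 1.1, together with three lemmas that are used again in Section 3, where we prove Theorem 1.2.

\section{Proof of Theorem 1.1}

Distances are measured in the maximum norm, and $B_\rho(x)$ is the ball of radius $\rho$. ``Connected'' refers to nearest neighbors, and ``$*$-connected'' to sites at distance one. We write $\partial S$ for the edge boundary of $S$ and $e(S,S')$ for the number of edges between $S$ and $S'$. We will use the following fact (\cite{DP}, \cite{Ti}).

\medskip
(T) {\it If a finite subset of $\Z$ and its complement are both connected, then its inner and outer vertex boundaries are each $*$-connected.}
\medskip

For a finite set $S$, a field $g$ and a configuration $\sigma$ equal to $+1$ outside $S$, put
\[
H_S(\sigma;g)=2\,\#\{x\sim y:\sigma_x\neq\sigma_y\}+\sum_{x\in S}(|g_x|-g_x\sigma_x),\qquad
F(S;g)=\frac1\beta\log\sum_\sigma e^{-\beta H_S(\sigma;g)} .
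\]
Let $\mu_{S,g}$ be the corresponding Gibbs measure. By FKG it decreases stochastically as $S$ grows. Minus boundary conditions are obtained by reversing both the spins and the field, so we always use plus boundary conditions and the two fields $\pm h$. The terms $|g_x|$ do not affect the measure, but they make $F$ bounded. Set
\[
\xi_x(S;g)=F(S\cup\{x\};g)-F(S\sm\{x\};g),\qquad C_1=4d+\beta^{-1}\log2 .
\]

\begin{lemma}
a) Replacing one value $g_x$ by $g_x'$ changes $F(S;g)$ by at most $C_1\min(|g_x-g'_x|,1)$. Also $|\xi_x(S;g)|\leq C_1$.

b) The increment $\xi_x(S;g)$ is nondecreasing in $S$, and
\begin{equation}
\label{xi}
\xi_x(S;g)=-\beta^{-1}\log\mu_{S\cup\{x\},g}(\sigma_x=1)-(|g_x|-g_x).
\end{equation}

c) If $S$ and $S'$ are disjoint, then
\[
0\leq F(S\cup S';g)-F(S;g)-F(S';g)\leq4\sum_{x\in S,\ y\in S',\ x\sim y}\mu_{S\cup S',g}(\sigma_x=-1).
\]
\end{lemma}

The function $F$ is $2$-Lipschitz in $g_x$. Given the other spins, the Boltzmann factors involving $\sigma_x$ sum to a number in $[e^{-4d\beta},2]$ if $x\in S$, and give a number in $[e^{-4d\beta},1]$ if $x\notin S$. This proves a). Formula (\ref{xi}) follows from the definitions, and the monotonicity follows from FKG. Finally, $H_S+H_{S'}-H_{S\cup S'}$ is four times the number of edges between $S$ and $S'$ with both spins equal to $-1$. Its positivity and Jensen's inequality give c).

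\medskip
The next lemma controls the fluctuations. Let $\mathcal A_n(x)$ be the family of finite sets whose inner vertex boundary lies in a $*$-connected set that contains $x$ and has at most $n$ sites. For a function $\Phi$ of the disorder put
\[
M_\Phi(A)=\E(\Phi\mid\eta_A)-\E\Phi,\qquad M'_\Phi(A)=\Phi-\E(\Phi\mid\eta_{A^c}).
\]

\begin{lemma}
Let $d\geq3$ and $\lambda,D>0$. Suppose that $\Phi$ depends on finitely many $\eta_y$, and changes by at most $C_1\min(|\eta_y-\eta_y'|,1)$ when one value $\eta_y$ is replaced by $\eta'_y$. If (\ref{weak}) holds with $\eps$ small enough in terms of $d,\lambda,D$ and an upper bound on $C_1$, then for all $x$ and $n\geq1$
\[
\Pr\Bigl(\max_{A\in\mathcal A_n(x)}\max(|M_\Phi(A)|,|M'_\Phi(A)|)>\lambda n\Bigr)\leq\exp(-Dn^{1/4}).
\]
\end{lemma}

Revealing one more variable $\eta_y$ changes the conditional expectation of $\Phi$ by a martingale difference bounded by $C_1(\min(|\eta_y|,1)+2\eps)$. By (\ref{weak}), this difference is conditionally sub-Gaussian with a parameter $s=s(\eps)$ that tends to $0$ with $\eps$, uniformly in the law. Let $X$ be either $M_\Phi$ or $M'_\Phi$. Then $X(\emptyset)=0$, and comparison of $A$ and $A'$ with $A\cap A'$ gives
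\begin{equation}
\label{incr}
\Pr(|X(A)-X(A')|>r)\leq4\exp\Bigl(-\frac{r^2}{8s^2|A\triangle A'|}\Bigr).
\end{equation}

The rest is the coarse-graining argument of \cite{FFS}. Let $A\in\mathcal A_n(x)$, so that $|\partial A|\leq2dn$. Let $A_k$ be the union of the dyadic cubes of side $2^k$ of which $A$ fills more than half. In a box $Q$ with sides at most $2^{k+1}$, the number of edges of $\partial A$ is at least $c2^{-k}\min(|Q\cap A|,|Q\sm A|)$, by the discrete Poincar\'e inequality. Hence $|A\triangle A_k|\leq C2^kn$. For the same reason there are at most $J_k=Cn2^{-k(d-1)}$ pairs of adjacent cubes of which exactly one lies in $A_k$. In particular $A_k=\emptyset$ if $J_k<1$.

These pairs determine $A_k$, and each of them meets the $*$-connected set in the definition of $\mathcal A_n(x)$. That set is covered by a walk from $x$ of $\ell^1$-length at most $2dn$. Listing the pairs in the order in which the walk visits them, we encode $A_k$ by at most $J_k$ integer vectors of total $\ell^1$-norm at most $2dn$, each with one of boundedly many labels. So for $J_k\geq1$ the pair $(A_k,A_{k+1})$ takes at most $\exp(C(k+1)J_k)$ values. Since $d\geq3$, this is at most $\exp(Cn2^{-3k/2})$.

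Apply (\ref{incr}) to all such pairs with $r=\lambda n2^{-k/4}/7$. These thresholds sum to less than $\lambda n$. For small $s$, the probability that one of them is exceeded is at most
\[
\sum_{k:\,J_k\geq1}4\exp\bigl(-c\lambda^2s^{-2}n2^{-3k/2}\bigr).
\]
In this range $n2^{-3k/2}\geq cn^{1/4}$, and Lemma 2 follows.

\medskip
The third lemma will show that mean free energies are nearly proportional to the volume, whatever the shape of the set.

\begin{lemma}
Let $\La$ be a cube and $f$ a function on its subsets that takes equal values on translates. Suppose that there are numbers $\alpha$ and $b_x$, with $\sum_{x\in\La}b_x=f(\La)$, such that for all disjoint $S,S'\subset\La$
\begin{align}
|f(S\cup S')-f(S)-f(S')|&\leq\alpha\,e(S,S'),\label{add}\\
f(S)&\leq\sum_{x\in S}b_x+\alpha\,e(S,\La\sm S).\label{core}
\end{align}
Then $\bigl|f(S)-f(\La)|S|/|\La|\bigr|\leq3\alpha|\partial S|$ for all $S\subset\La$.
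\end{lemma}

Applying (\ref{core}) also to $\La\sm S$ and using (\ref{add}), we get $|f(S)-\sum_{x\in S}b_x|\leq2\alpha\,e(S,\La\sm S)$. Regard $\La$ as a torus of side $L$, and let $\tilde S$ be a uniformly random cyclic shift of $S$. Since $e(\tilde S,\La\sm\tilde S)\leq|\partial S|$, the mean of $f(\tilde S)$ is within $2\alpha|\partial S|$ of $f(\La)|S|/|\La|$.

The set $\tilde S$ is obtained by cutting $S$ along $d$ hyperplanes and translating the pieces. On average the cuts remove at most $d|S|/L$ edges. This is at most $|\partial S|/2$, because every lattice line meeting $S$ contains two edges of $\partial S$. Reassembling the pieces creates at most $|\partial S|/2$ edges. By (\ref{add}), the mean of $|f(\tilde S)-f(S)|$ is at most $\alpha|\partial S|$. Lemma 3 is proved.

\medskip
{\it The choice of the uniform field.} Fix a cube $\La$. For $0\leq t\leq1$ let $h=u+t\eta$ and $f^\pm(S)=\E F(S;\pm h)$. The difference $f^+(\La)-f^-(\La)$ is continuous in $(t,u)$, tends to $\pm2|\partial\La|$ as $u\to\pm\infty$, and satisfies
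\begin{equation}
\label{deriv}
\frac{\partial}{\partial u}\bigl(f^+(\La)-f^-(\La)\bigr)=\sum_{x\in\La}\E\bigl(\mu_{\La,h}(\sigma_x)+\mu_{\La,-h}(\sigma_x)\bigr)>0 .
\end{equation}
Indeed, each term is the difference of the mean magnetizations under plus and minus boundary conditions. So there is a unique $u=u(t)$ for which
\begin{equation}
\label{balance}
f^+(\La)=f^-(\La).
\end{equation}
It is continuous in $t$, and $u(0)=0$. With this choice of $u$, define the continuous function
\[
p=p(t)=\max_{\pm}\,\max_{x\in\La}\,\E\,\mu_{\La,\pm h}(\sigma_x=-1).
\]

By Lemma 1 c) and FKG, both $f^\pm$ satisfy (\ref{add}) with $\alpha=4p$. Order the sites of $\La$, and write $S_x=\{y\in S:y\leq x\}$. Then $F(S;g)=\sum_{x\in S}\xi_x(S_x;g)$, so Lemma 1 b) gives (\ref{core}) with $b_x=\E\,\xi_x(\La_x;\pm h)$. Lemma 3 and (\ref{balance}) now imply
\begin{equation}
\label{means}
|f^+(S)-f^-(S)|\leq24p\,|\partial S|,\qquad S\subset\La .
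\end{equation}

{\it The Peierls estimate.} For $A\subset\La$, let $\mathcal E_A$ be the event that every edge of $\partial A$ has spin $-1$ at its end in $A$ and spin $+1$ at its other end. Separating the energies inside and outside $A$, we find
\begin{equation}
\label{peierls}
\beta^{-1}\log\mu_{\La,h}(\mathcal E_A)\leq-2|\partial A|+F(A;-h)+F(\La\sm A;h)-F(\La;h).
\end{equation}
By Lemma 1 c), $F(A;g)+F(\La\sm A;g)\leq F(\La;g)$. We condition this inequality on $\eta_A$ when $g=-h$, and on $\eta_{A^c}$ when $g=h$. With $\Phi^\pm=F(\La;\pm h)$ this gives
\begin{align*}
F(A;-h)&\leq M_{\Phi^-}(A)+f^-(\La)-f^-(\La\sm A)\leq M_{\Phi^-}(A)+f^-(A)+4p|\partial A|,\\
F(\La\sm A;h)&\leq F(\La;h)-M'_{\Phi^+}(A)-f^+(A).
\end{align*}
Substituting into (\ref{peierls}) and using (\ref{means}), we obtain the main inequality
\begin{equation}
\label{main}
\beta^{-1}\log\mu_{\La,h}(\mathcal E_A)\leq-(2-28p)|\partial A|+M_{\Phi^-}(A)-M'_{\Phi^+}(A).
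\end{equation}

If $\sigma_x=-1$, let $A(x)$ be the cluster of minus spins containing $x$, with its holes filled in. Then $\mathcal E_{A(x)}$ occurs. By (T), the possible values of $A(x)$ with $|\partial A(x)|=n$ belong to $\mathcal A_{2n}(x)$, and there are at most $e^{Cn}$ of them, where $C=C(d)$. Assume that $p\leq1/56$. Then (\ref{main}) and Lemma 2 with $\lambda=1/8$ give
\begin{equation}
\label{tail}
\E\,\mu_{\La,h}\bigl(\sigma_x=-1,\ |\partial A(x)|=n\bigr)\leq e^{(C-\beta)n}+2\exp(-Dn^{1/4}).
\end{equation}
The same holds for $-h$. Choose $\beta_0\geq1$ and $D$ so that the right side sums to at most $1/100$ for $\beta\geq\beta_0$, and then choose $\eps\le1/2$ by Lemma 2. These choices depend only on $d$.

We have shown that $p(t)\leq1/56$ implies $p(t)\leq1/100$. At $t=0$ the field vanishes and the right side of (\ref{peierls}) is at most $-2|\partial A|$, so $p(0)\leq1/100$. By continuity $p(1)\leq1/100$, and (\ref{tail}) holds at $t=1$.

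\medskip
{\it The infinite volume limit.} Let $u_L$ be the value $u(1)$ for $\La=B_L(0)$. We have $|u_L|\leq2d+2$, since a larger uniform field would dominate the neighbors of a site with $|\eta_x|\leq\eps$ and contradict $p(1)\leq1/100$. Let $u_*$ be a limit point of $u_L$. By FKG, an upper bound on the probability of a decreasing local event in $B_L(0)$ also holds in any smaller cube. In a fixed cube we can let $u_L\to u_*$, and then let that cube grow. This gives $\pm m^\pm(u_*)\geq98/100$. In the same way (\ref{tail}) shows that, almost surely, $\mu^+_{u_*}$ has no infinite cluster of minus spins and $\mu^-_{u_*}$ has no infinite cluster of plus spins.

The right side of (\ref{deriv}) at $t=1$ is at least $|\La|(m^+(u)-m^-(u))$, and its integral over $u$ is $4|\partial\La|$. Hence $m^+(u)=m^-(u)$ for almost every $u$. Passing through such a value, we see that almost surely
\begin{equation}
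\label{order}
\mu^-_{u'}\ \text{ stochastically dominates }\ \mu^+_{u}\qquad\text{if } u<u' .
\end{equation}
Thus for $u>u_*$ the state $\mu^-_u$ has no infinite minus cluster. Remove from a large cube all sites joined by a path of minus spins to the outside of the cube. Remove also the neighbors of these sites and of the minus spins outside. With probability tending to one, the remaining set $S$ contains any given finite set. Given $S$, the spins in it have law $\mu_{S,h}$, which dominates $\mu^+_u$. Therefore $\mu^-_u=\mu^+_u$. The case $u<u_*$ is symmetric, and Theorem 1.1 is proved.

\section{Proof of Theorem 1.2}

Fix $\beta>\beta_c$. Constants may now depend on $d$ and $\beta$. Near $\beta_c$, fixing a spin to be $+1$ is no longer cheap. We will show that it costs almost the same as in the pure model, and subtract that cost.

For any $S\subset\Z$ and any finitely supported field $g$, let $\mu_{S,g}$ be the limit of $\mu_{S\cap B_L(0),g}$ as $L\to\infty$. Define $\xi_x(S;g)$ by (\ref{xi}), and put
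\[
R(S;g)=\frac1\beta\log\mu_{S,0}\Bigl(e^{-\beta\sum_{x\in S}(|g_x|-g_x\sigma_x)}\Bigr).
\]
For finite $S$ this equals $F(S;g)-F(S;0)$. We omit $S$ when $S=\Z$, so $\mu_0$ is the plus state of the pure model. By passage to the limit, $R$ satisfies the Lipschitz bound of Lemma 1 a), and $\xi_x$ is monotone in $S$. Moreover $R$ is additive over disjoint sets with no edges between them, and its increments are
\[
\zeta_x(S;g):=R(S\cup\{x\};g)-R(S\sm\{x\};g)=\xi_x(S;g)-\xi_x(S;0),\qquad|\zeta_x|\leq2C_1 .
\]

We need three known results on the pure model with $d\geq3$ and $\beta>\beta_c$. For the random cluster (FK) model and its coupling with the spins, we refer to \cite{Gr}.

\medskip
(P1) (Duminil-Copin, Goswami and Raoufi \cite{DGR}.) The covariance of $\sigma_x$ and $\sigma_y$ under $\mu_0$ is at most $Ce^{-c|x-y|}$.

(P2) (Bodineau \cite{Bo2}.) The free and wired FK measures with cluster weight $2$ and edge parameter $1-e^{-2\beta}$ coincide. We denote this measure by $\phi$. Thus $\phi(0\leftrightarrow\infty)=m^*$.

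(P3) (Pisztora \cite{Pi}, together with Bodineau \cite{Bo1}.) For $v\in\Z$ let $Q_v=Kv+[0,K)^d$ and $\hat Q_v=\bigcup_{|w-v|\leq2}Q_w$. Call the block $v$ good if $Q_v$ contains an open path of diameter at least $K/2$, and any two open paths of diameter at least $K/2$ in $\hat Q_v$ are connected inside $\hat Q_v$. Given the edges outside $\bigcup_{|w-v|\leq5}Q_w$, the $\phi$-probability that $v$ is bad is at most $q(K)$, where $q(K)\to0$ as $K\to\infty$.

\begin{lemma}
a) If $S$ and $S'$ agree in $B_\rho(x)$, then $|\xi_x(S;0)-\xi_x(S';0)|\leq Ce^{-c\rho}$.

b) For every $\gamma>0$ there are $\rho,\theta>0$ such that the following holds for all $x$, $S$ and $g$. If $|g|\leq\theta$ on $B_\rho(x)$, then $\zeta_x(S;g)\geq-\gamma$. If in addition $\mu_g(\sigma_y)\geq m^*-\theta$ for all $y\in B_\rho(x)$, then $\zeta_x(S;g)\leq\gamma$.
\end{lemma}

To prove a), let $B=B_\rho(x)$ and assume that $x\in S$. By monotonicity it suffices to compare $S\cap B$ with $S\cup B^c$. The measure $\mu_{S\cup B^c,0}$ is $\mu_0$ with infinite fields on $B\sm S$. After we add the field $4d$ on the inner boundary of $B$, it dominates $\mu_{S\cap B,0}$ in $B$. By the GHS inequality \cite{GHS}, covariances decrease when nonnegative fields increase. So by (P1) the added field raises the mean of $\sigma_x$ by at most $C\rho^{d-1}e^{-c\rho}$. The probabilities in (\ref{xi}) are at least $1/2$, and a) follows.

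For b), choose $B=B_{\rho_0}(x)$ so that the bound in a) is at most $\gamma/2$. We have
\[
\xi_x(S\cap B;g)\leq\xi_x(S;g)\leq\xi_x(S\cup B^c;g).
\]
The left side depends continuously on the restriction of $g$ to $B$, which gives the first claim. The right side is one of finitely many continuous functions of $g_x$ and of the marginal of $\mu_g$ on $B$. Take $x=0$ and let $\rho\to\infty$, $\theta\to0$. Under both hypotheses, any limit point of $\mu_g$ is a zero field Gibbs state with magnetization at least $m^*$ at every site. Since $\mu_0$ dominates it, it equals $\mu_0$. This gives the second claim.

\medskip
Next we give a deterministic criterion for a site to be in the plus phase. A {\it move at $x$} is a pair $(A,N)$ of finite sets, where $N$ is $*$-connected and contains $x$ and both ends of every edge of $\partial A$. Let $g^{A,N}$ be the field obtained by reversing $g$ on $A$ and then setting it to zero on $N$. For a constant $\kappa>0$ put
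\[
G_x(g)=\max_{(A,N)}\bigl(R(g^{A,N})-R(g)-\kappa|N|\bigr),
\]
where the maximum is over moves at $x$. It is attained because $g^{A,N}$ takes finitely many values. Setting a value of the field to zero can only increase $R$. Adding a path to $N$ therefore shows that
\begin{equation}
\label{lip}
G_y(g)\leq G_x(g)+\kappa|x-y| .
\end{equation}

\begin{proposition}
There is $\kappa=\kappa(d,\beta)>0$ with the following property. For all $a,\theta>0$ there are $\rho',\theta'>0$ such that, if $G_x(g)\leq a$ and $|g|\leq\theta'$ on $B_{\rho'}(x)$, then $\mu_g(\sigma_x)\geq m^*-\theta$.
\end{proposition}

The first part of the proof is a coarse-grained Peierls argument in the spirit of \cite{DLX}. Sample $\omega$ from $\phi$, give the infinite clusters spin $+1$, and give the finite clusters independent fair signs. The spins then have law $\mu_0$. Let $W(\omega;g)$ be the conditional expectation of $\exp(-\beta\sum_y(|g_y|-g_y\sigma_y))$ given $\omega$, so that $\phi(W(\cdot\,;g))=e^{\beta R(g)}$. Let $\nu_g$ be the joint law tilted by this exponential. Under $\nu_g$ the spins have law $\mu_g$, and given the spins, each edge with equal spins is open independently with probability $1-e^{-2\beta}$. We claim that for suitable $K$ and $\kappa$
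\begin{equation}
\label{fk}
\nu_g(\text{the open cluster of $x$ is finite and has diameter}\geq\rho)\leq Ce^{\beta G_x(g)-\rho/K}.
\end{equation}

Group the bad blocks into components, linking two of them if their distance is at most $9$. For large $K$ all components are almost surely finite, by (P3). Suppose that the event in (\ref{fk}) occurs with $\rho\geq10K$. Take the set of blocks that meet the cluster, and fill in its holes. Every block $v$ in the outer boundary of this set is bad, because the cluster contains a long path in $\hat Q_v$ but does not meet $Q_v$. By (T), there is a component $\Gamma$ of some size $n\geq\rho/K$ within distance $n$ of the block of $x$. There are at most $e^{Cn}$ candidates for $\Gamma$. Until $K$ is chosen, $C$ depends only on $d$.

Fix a candidate $\Gamma$. The blocks within distance $8$ of $\Gamma$ form a connected set. Let $V_0,\dots,V_\ell$ be the connected components of its complement, regarded as sets of sites, with $V_0$ infinite. Then $\ell\leq Cn$. The {\it shell} of $V_j$ consists of its blocks that are adjacent to a block outside $V_j$. Each shell is $*$-connected by (T). Its blocks are at distance $9$ from $\Gamma$, so they are good if $\Gamma$ is a component.

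Let $U$ be the set of edges inside the union of the blocks within distance $5$ of $\Gamma$. Let $N$ be the union of the blocks within distance $12$ of $\Gamma$, together with a shortest path to $x$. Then $|N|\leq CK^dn$. For $J\subset\{1,\dots,\ell\}$ and $A_J=\bigcup_{j\in J}V_j$, the pair $(A_J,N)$ is a move at $x$.

The event that all shells are good does not depend on the edges in $U$. Fix a configuration outside $U$ in this event. The long paths in the blocks of the $j$-th shell are connected to each other outside $U$. Let $\mathcal C_j$ be their cluster and $\tau_j$ its spin. An open path that starts in $V_j\sm N$ and leaves $V_j$ crosses the shell, and is connected there to these long paths without using $U$. It follows that $\mathcal C_j\cap(V_j\sm N)$ does not depend on the edges in $U$. All other clusters meeting $V_j\sm N$ lie in $V_j$ and do not depend on these edges either. Hence, for any field $g'$ vanishing on $N$,
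\[
W(\omega;g')=\mathrm E\Bigl(\,\prod_{j=0}^\ell w_j(\tau_j;g')\Bigm|\omega\Bigr),
\]
where $w_j$ depends only on $\tau_j$, on $g'$ in $V_j$, and on the edges outside $U$. For $j\geq1$ the set $V_j$ is finite, so $w_j(-\tau;g')=w_j(\tau;-g')$.

Whether $\mathcal C_0$ is infinite does not depend on the edges in $U$, and so neither does the law of $\tau_0$. An infinite $\mathcal C_j$ must equal $\mathcal C_0$. Thus, given $\tau_0$, all $\tau_j$ equal $\tau_0$ with probability at least $2^{-\ell}$. For any two extensions $\omega,\omega'$ of the fixed configuration we get
\[
W(\omega;g)\leq W(\omega;g^{\emptyset,N})\leq\sum_J\mathrm E_{\tau_0}\prod_{j=0}^\ell w_j(\tau_0;g^{A_J,N})\leq2^\ell\sum_JW(\omega';g^{A_J,N}).
\]
Given the edges outside $U$, the $\phi$-probability that all blocks of $\Gamma$ are bad is at most $q(K)^{n/11^d}$, by (P3). Averaging over $\omega'$ and over the edges outside $U$, we obtain
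\[
\nu_g(\Gamma\text{ is a component})\leq q(K)^{n/11^d}\,4^\ell\,e^{\beta\kappa|N|+\beta G_x(g)} .
\]
Choose $K$ large and then $\kappa$ small, so that the sum over all candidates of size $n$ is at most $e^{\beta G_x(g)-n}$. This proves (\ref{fk}).

To finish the proof, take $x=0$ and a sequence of fields $g_k\to0$ pointwise with $G_0(g_k)\leq a$. It suffices to show that every limit point $\nu$ of $\nu_{g_k}$ has $\nu(\sigma_0)\geq m^*$. Under $\nu$ the spins form a zero field Gibbs state, and the edges are opened by the same rule as before. In particular, finite clusters carry fair signs. By (\ref{lip}) and (\ref{fk}), $\nu$ has no infinite open cluster with spin $-1$. Hence $\nu(\sigma_0)=\nu(0\leftrightarrow\infty)$.

Consider two cubes $B\subset B'$ centered at $0$. Condition on the spins outside $B'$ and on the set of sites of $B'$ joined by open paths to a minus spin outside $B'$. As $B'$ grows, this set misses $B$ with probability tending to one. In that case the remaining edges have an FK law with partly wired and partly free boundary, which dominates the free FK measure in $B$. Letting $B'$ and then $B$ grow, we get from (P2) that $\nu$ dominates $\phi$ on increasing local events of the edges. So $\nu(0\leftrightarrow\infty)\geq m^*$, and Proposition 1 is proved.

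\medskip
We now turn to the theorem. Fix a cube $\La$, let $u=u(t)$ be given by (\ref{balance}), and put $h=(u+t\eta)1_\La$. Set $r^\pm(S)=\E R(S;\pm h)$, so that $r^+(\La)=r^-(\La)$. We redefine
\[
p(t)=\max_\pm\,\sup_{x\in\Z}\,\E\bigl(m^*-\mu_{\pm h}(\sigma_x)\bigr)_+ .
\]
Then $p(0)=0$. The function $p$ is continuous, because $\mu_g$ depends continuously in total variation on $(g_x)_{x\in\La}$. We will show that for small $\delta$, and for $\eps$ small in terms of $\delta$ but independent of $\La$,
\begin{equation}
\label{boot}
p(t)\leq\delta\quad\text{implies}\quad|u(t)|\leq C\eps\ \text{ and }\ p(t)\leq\delta/2 .
\end{equation}
Assume from now on that $p(t)\leq\delta\leq m^*/2$.

\medskip
{\it The uniform field is small.} By symmetry we may suppose that $u>0$. Lemma 1 a) and Jensen's inequality give
\[
r^+(\La)\geq R(\La;u1_\La)-2C_1\eps|\La|\geq-\bigl(u(1-m^*)+2C_1\eps\bigr)|\La| .
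\]
Jensen's inequality under $\mu_{\La,-h}$ gives $R(\La;-h)\leq-\sum_{x\in\La}(|h_x|+h_x\mu_{\La,-h}(\sigma_x))$. Each term of the sum is nonnegative, and it is at least $u(1+\mu_{-h}(\sigma_x))-2\eps$ when $|\eta_x|\leq\eps$. Hence
\[
r^-(\La)\leq-\bigl(u(1+m^*-\delta-2\eps)-2\eps\bigr)|\La| .
\]
Since $r^+(\La)=r^-(\La)$, we conclude that $|u|\leq C\eps$.

\medskip
{\it Comparison of the means.} Let $\gamma\in(0,1)$ be a small constant, to be chosen in terms of $d$ and $\beta$ only, and take $\rho,\theta$ from Lemma 4 b). If $|u|+\eps\leq\theta$, the hypotheses of that lemma fail at a given site with probability at most $|B_\rho(0)|(\eps+\delta/\theta)$. So for small $\delta$ and $\eps$
\begin{equation}
\label{small}
\E\,|\zeta_x(S;\pm h)|\leq2\gamma\qquad\text{for all $x$ and $S$.}
\end{equation}
Deleting from $S$ the sites adjacent to $S'$ makes $R$ additive. Thus $r^\pm$ satisfy (\ref{add}) with $\alpha=4\gamma$, for all disjoint finite sets. For $S\subset\La$ and $x\in S$, the monotonicity of $\xi_x$, Lemma 4 a) and (\ref{small}) give
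\[
\E\,\zeta_x(S_x;\pm h)-\E\,\zeta_x(\La_x;\pm h)\leq\min\bigl(4\gamma,\ Ce^{-c\,\mathrm{dist}(x,\La\sm S)}\bigr).
\]
Bound the minimum by the geometric mean and sum over $x\in S$. This gives (\ref{core}) with $\alpha=C\sqrt\gamma$ and $b_x=\E\,\zeta_x(\La_x;\pm h)$. By Lemma 3,
\begin{equation}
\label{means2}
|r^+(S)-r^-(S)|\leq C\sqrt\gamma\,|\partial S|
\end{equation}
for $S\subset\La$. This extends to all finite $S$, because $r^\pm(S\sm\La)=0$ and $e(S\cap\La,S\sm\La)\leq|\partial(S\cap\La)|\leq|\partial S|$.

\medskip
{\it Estimate of $G_x(h)$.} Take $\rho',\theta'$ from Proposition 1 with $a=\kappa\rho$ and the above $\theta$. Let $\eps$ be so small that $|u|+\eps\leq\min(\theta,\theta')$. Put
\[
Y_y=2C_1\,\#\{z\in B_{\rho+\rho'}(y):|\eta_z|>\eps\},\qquad Y(N)=\sum_{y\in N}Y_y .
\]
For small $\eps$, the conditional expectation of $Y_y$ given any set of the variables $\eta_z$ is at most $Y_y+\gamma$.

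Let $(A,N)$ be any fixed move at $x$. Write $I=A\sm N$ and $O=A^c\sm N$. There are no edges between $I$ and $O$, and $|\partial I|\leq2d|N|$. Add the sites of $N$ to $I\cup O$ one at a time. The first part of Lemma 4 b) and (\ref{small}) give
\[
R(I;\pm h)+R(O;\pm h)\leq R(\pm h)+\gamma|N|+Y(N),\qquad
r^-(\Z)\leq r^-(I)+r^-(O)+2\gamma|N| .
\]
As in Section 2, we condition the first inequality on $\eta_A$ for $-h$ and on $\eta_{A^c}$ for $h$. With $\Phi^\pm=R(\pm h)$ we obtain, almost surely for all moves at once,
\begin{align}
R(I;-h)&\leq M_{\Phi^-}(A)+r^-(I)+4\gamma|N|+Y(N),\label{in}\\
R(O;h)&\leq R(h)-M'_{\Phi^+}(A)-r^+(I)+2\gamma|N|+Y(N).\label{out}
\end{align}

Now let $(A,N)$ be a move that attains $G_x(h)$, and put $g=h^{A,N}$. If $y\in N$ and $(A',N')$ is a move at $y$, then $(A\triangle A',N\cup N')$ is a move at $x$, and it turns $h$ into $g^{A',N'}$. By maximality, $G_y(g)\leq0$ for every $y\in N$. If also $Y_y=0$, then (\ref{lip}), Proposition 1 and Lemma 4 b) show that $\zeta_y(S;g)\leq\gamma$ for all $S$. If $Y_y\neq0$, then $\zeta_y(S;g)\leq2C_1\leq Y_y$. Since $g=-h$ on $I$ and $g=h$ on $O$, it follows that
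\[
R(g)\leq R(I;-h)+R(O;h)+\gamma|N|+Y(N).
\]
Combining this with (\ref{in}), (\ref{out}) and (\ref{means2}), we arrive at
\begin{equation}
\label{gain}
G_x(h)\leq M_{\Phi^-}(A)-M'_{\Phi^+}(A)+3Y(N)-(\kappa-C\sqrt\gamma)|N| .
\end{equation}
Here $C$ depends only on $d$ and $\beta$. We fix $\gamma$ so that $C\sqrt\gamma\leq\kappa/4$.

If $G_x(h)>0$, then one of the first three terms on the right of (\ref{gain}) exceeds $\kappa|N|/4$. Since $A\in\mathcal A_{|N|}(x)$, Lemma 2 shows that for the first two terms this has probability tending to $0$ with $\eps$.

For the third term, let $b=|B_{\rho+\rho'}(0)|$ and $c_0=\kappa/(24C_1b)$. There are at most $e^{Cn}$ choices of $N$ with $n$ sites. The inequality $3Y(N)>\kappa n/4$ requires that more than $c_0n$ of the at most $bn$ sites near $N$ have $|\eta_z|>\eps$. The total probability is at most $\sum_{n\geq1}(e^C2^b\eps^{c_0})^n$, which also tends to $0$.

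Thus $\Pr(G_x(h)>0)\to0$ as $\eps\to0$, uniformly in $x$, $t$, $\La$ and the law of the field. Apply Proposition 1 once more, now with accuracy $\delta/4$. It gives $\E(m^*-\mu_h(\sigma_x))_+\leq\delta/2$ for small $\eps$. The same argument applies to $-h$, and (\ref{boot}) follows.

By continuity, $p(1)\leq\delta$ and $|u(1)|\leq C\eps$ for every cube $\La$. By FKG, $\E\,\mu_{\La,\pm h}(\sigma_x)\geq m^*-\delta$ at $t=1$. Passing to infinite volume as in Section 2 completes the proof of Theorem 1.2.

\end{document}
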